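\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\T}{\mathbb T}\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}\newcommand{\cE}{\mathcal E}
\newcommand{\sP}{\mathscr P}\newcommand{\sH}{\mathscr H}
\newcommand{\fp}{\mathfrak p}\newcommand{\fm}{\mathfrak m}
\newcommand{\e}{\mathbf e}\newcommand{\bn}{\mathbf n}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\alg}{\mathrm{alg}}\newcommand{\Sym}{\mathrm{Sym}}
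\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Harder's conjecture and principal parts along Humbert surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a primitive cusp form of level one and weight $w=2k+j-2$, where $k\ge3$ and $j\ge2$ is even. We prove Harder's conjecture for $f$ at every prime $p>w$, Eisenstein primes included. In the Hecke algebra of Siegel cusp forms, the congruence holds modulo the full power of the prime that divides $L^{\alg}(k+j,f)$. We also prove it at ordinary primes $5\le p<w$, outside one explicit configuration, after a correction by the denominator of $\zeta(-1-j)$. Examples show that at small primes neither this correction nor ordinarity can be omitted.
\end{abstract}

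\maketitle
\tableofcontents

\section{Introduction}

Fix $k\ge3$ and an even $j\ge2$, and put $w=2k+j-2$. Let $f=\sum a(m;f)q^m\in S_w(\SL_2(\Z))$ be primitive, and let $\fp$ be a prime of $\Q(f)$ above $p$. Write $\mathcal S_{k,j}$ for the space of Siegel cusp forms of degree two, level one and weight ${\det}^k\Sym^j$. Harder's conjecture \cite{Ha}, as formulated in \cite{A1,KT}, says the following. If $p>w$ and $\fp\mid L^{\alg}(k+j,f)$, then some eigenform $F\in\mathcal S_{k,j}$ and some prime $\mathfrak P\mid\fp$ satisfy
\begin{equation}\label{harder}
L_\ell(X,F,\mathrm{Spin})\equiv L_\ell(X,f)(1-\ell^{k-2}X)(1-\ell^{k+j-1}X)\pmod{\mathfrak P}
\end{equation}
for all primes $\ell$. A second form of the conjecture allows ordinary primes of any size and asks for congruences modulo prime powers; see \cite{BFG} and \cite[Conjecture~4.2]{GRS}.

The first case, $(k,j,p)=(10,4,41)$, is due to Chenevier and Lannes \cite{CL}. Further cases were obtained by Atobe, Chida, Ibukiyama, Katsurada and Yamauchi \cite{A1}, who later gave a general criterion for even $k$ and $4\mid j$ \cite{A2}. The closest earlier result is that of Katsurada and Takeda \cite{KT}. They prove \eqref{harder} for $k\ge4$ and $p>w$ when the Galois image of $f$ is large, $f$ is congruent to no other primitive form, $p\nmid\zeta(-1-j)$, and four conditions involving an imaginary quadratic field hold. One of these asks that a Fourier coefficient of a Klingen--Eisenstein series be non-zero modulo $\fp$; Takeda \cite{Ta} gives a finite test for it.

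We remove all these hypotheses, and we also treat prime powers and small primes. Let $\cO$ be the valuation ring of $\Q(f)_\fp$, let $\ord$ be its normalized valuation, and let $\T$ be the Hecke algebra of $\mathcal S_{k,j}$ over $\cO$ (Subsection~\ref{ss:hecke}).

\begin{thm}[Main theorem]\label{main}
Let $k\ge3$, let $j\ge2$ be even, and assume one of the following.
\begin{enumerate}
\item[(A)] $p>w$.
\item[(B)] $p\ge5$, $\fp\nmid a(p;f)$, and at least one of these three statements is false:
\[
a(p;f)\equiv1\bmod\fp;\qquad p\mid\zeta(1-w);\qquad p-1\text{ divides }k-2\text{ or }k+j-1.
\]
\end{enumerate}
Put
\[
m_\fp=\ord L^{\alg}(k+j,f)+\min\{0,\ord\zeta(-1-j)\},
\]
and suppose that $m_\fp>0$. Then there is an $\cO$-algebra homomorphism $\T\to\cO/\fp^{m_\fp}$ which, for every prime $\ell$, sends the spinor Hecke polynomial to
\[
L_\ell(X,f)(1-\ell^{k-2}X)(1-\ell^{k+j-1}X).
\]
In particular, some eigenform $F\in\mathcal S_{k,j}$ satisfies \eqref{harder} for every $\ell$. If $F$ is unique up to scalars, the congruence holds modulo $\fp^{m_\fp}$.
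\end{thm}

The second term of $m_\fp$ vanishes unless $p-1\mid j+2$. So in case (A) we have $m_\fp=\ord L^{\alg}(k+j,f)$, and the theorem contains Harder's conjecture. For $p<w$, Section~\ref{s:ex} shows that both this term and ordinarity are needed. We do not know what happens in the configuration excluded in (B), nor whether a single eigenform always realizes the congruence modulo $\fp^{m_\fp}$.

Our periods come from the integral cohomology of $\SL_2(\Z)$. When $p>w$ and $\overline\rho_f$ is irreducible, they agree up to units with those of \cite{KT}. At an Eisenstein prime there is more than one lattice to choose from, and the choice matters: for the lattice of modular symbols the conjecture is false (Example~\ref{ex691}). Remark~\ref{ratio} gives a consequence that involves no periods.

The proof follows Harder's principle that a denominator of an Eisenstein class forces a congruence. We work with principal parts along Humbert surfaces, modulo those of meromorphic Siegel modular forms. The constant term of one explicit principal part is $\zeta(-1-j)L(k+j,f)$. To show that its Eisenstein component is not too divisible by $\fp$, we construct an integral linear form by pairing a Fourier--Jacobi coefficient with an Eisenstein series of half-integral weight. Its value on that component is a product of two twisted critical values of $f$. We prove that these are simultaneously non-zero modulo $\fp$ for suitable characters of $3$-power conductor.

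Several ingredients have precedents. Classes supported on products of modular curves appear in work of Weissauer and of Petersen \cite{Pe2}. Wall crossing for Fourier coefficients is used in \cite{Bo,DMZ}, and testing a principal part against a holomorphic form is Borcherds' obstruction principle. Brown \cite{Br} uses a similar product of twisted values, assumed to be a unit, for Saito--Kurokawa congruences. Section~\ref{s:nv} combines the Galois averaging of Washington \cite{Wa} and Kim--Sun \cite{KS} with arguments of Ihara and Ash--Stevens \cite{AS}. For recent work on modular symbols with prime-power denominators, see \cite{CD}.

Section~\ref{s:ell} treats periods and Hecke algebras, and Section~\ref{s:nv} the twisted values. The principal parts are constructed in Section~\ref{s:pp} and the linear form in Section~\ref{s:lin}. Section~\ref{s:proof} proves Theorem~\ref{main}, and Section~\ref{s:ex} contains the examples.

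\section*{Notation}

We assume (A) or (B) until Section~\ref{s:ex}. Put $n=w-2$, $\kappa=k-2$, $K=\Q(f)_\fp$ and $\F=\cO/\fp$. Fix an isomorphism $\C\simeq\overline K$ over $\Q(f)$. The words \emph{integral} and \emph{unit} refer to $\ord$, and $x\sim y$ means that $x$ is a unit times $y$.

We write $\e(x)=e^{2\pi ix}$, $\Gamma=\SL_2(\Z)$, $\Gamma^{(2)}=\Sp_2(\Z)\subset\GL_4(\Z)$, $\bn(x)=\sm1x01$ and $U=\bn(\Z)$. The Gauss sum of $\chi$ is $\mathfrak g(\chi)$. Dirichlet characters are extended by zero to non-integers. We put $G_h=\zeta(1-h)/2+\sum\sigma_{h-1}(m)q^m$ and $G=G_{j+2}$.

For a ring $R$, let $V_R=\Sym^n(R^2)$, and put $V=V_\C$. We identify $V_R$ with the polynomials of degree at most $n$ in $\omega$ by sending a vector $u$ to $u_1-u_2\omega$. The coefficient of $\omega^n$ is a $U$-invariant linear form $\epsilon$, and $\epsilon(u^av^b)=u_2^av_2^b$. A non-zero $u\in\Q^2$ also denotes the cusp $u_1/u_2$. For a symmetric matrix $Y$ we put $Y[u,v]={}^tuYv$ and $Y[u]=Y[u,u]$.

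\section{Periods and Hecke algebras}\label{s:ell}

\subsection{Algebraic $L$-values}

For cusps $x,y$ and $R\in V$, define the $\Gamma$-invariant modular symbols
\[
\varphi^\pm\{x,y\}(R)=\frac1{2\Omega^\pm}\left(\int_x^yf(\omega)R(\omega)\,d\omega\mp\int_{-x}^{-y}f(\omega)R(-\omega)\,d\omega\right).
\]
We choose $\Omega^\pm$ so that the class of $\gamma\mapsto\varphi^\pm\{\infty,\gamma\infty\}$ is a primitive vector in the image of $H^1(\Gamma,V_\cO^\vee)\to H^1(\Gamma,V_K^\vee)$. By Manin's theorem, the values of $\varphi^\pm$ on $V_\cO$ lie in $K$ and have bounded denominators.

Put $\Lambda(s,f\otimes\chi)=(2\pi)^{-s}\Gamma(s)L(s,f\otimes\chi)$. For $\chi$ primitive modulo $N$, $1\le s\le w-1$ and $\pm=(-1)^s\chi(-1)$, set
\begin{equation}\label{Lalg}
\begin{split}
L^{\alg}(s,f\otimes\chi)&=i^s\mathfrak g(\bar\chi)\Lambda(s,f\otimes\chi)/\Omega^\pm\\
&=\sum_{x\bmod N}\bar\chi(x)\,\varphi^\pm\{x/N,\infty\}\bigl((\omega-x/N)^{s-1}\bigr).
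\end{split}
\end{equation}

Let $\T_w$ be the Hecke algebra of $S_w(\Gamma)$ over $\cO$. Let $\fm$ be the maximal ideal given by $f$, and let $1_f\in\T_w\otimes K$ be the idempotent of $f$. If $p>w$, the groups $H^1(\Gamma,V_\cO^\vee)$ and $H^1(U,V_\cO^\vee)$ are torsion-free. The same holds for their ordinary parts when $p\ge5$. Hence the two classes above are elements $\delta^\pm$ of $H=H^1_{\mathrm{par}}(\Gamma,V_\cO^\vee)_\fm$.

\begin{rem}\label{ratio}
If $p>w$ and $1<s<w-1$, then $L^{\alg}(s,f)$ is integral. Indeed, $\varphi^\pm\{\infty,\gamma\infty\}$ differs from an integral cocycle vanishing on $U$ by the coboundary of a multiple of $\epsilon$, and we may evaluate at $\gamma=\sm0{-1}10$ and $\omega^{s-1}$. So for $p>w$, Theorem~\ref{main} yields \eqref{harder} whenever $\fp$ divides a quotient $\Lambda(k+j,f)/\Lambda(s,f)$ with $1<s<w-1$ and $s\equiv k\bmod2$.
\end{rem}

The next lemma is a form of Hida's congruence formula. Here $(f,f)=\int_{\Gamma\backslash\HH}|f|^2y^{w-2}dx\,dy$.

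\begin{lem}\label{eta}
There is a non-zero $\eta\in\cO$ such that $\eta1_f\in\T_w$ and $(f,f)/(\eta\Omega^+\Omega^-)$ is integral.
\end{lem}

\begin{proof}
We first show that one of the sign spaces $H^\pm$ is free of rank one over $\T_{w,\fm}$. If $f$ is not ordinary, then $p>w$ and $\overline\rho_f$ is irreducible, and this is \cite[Theorem~2.1]{FJ}.

Let $f$ be ordinary. By Ohta's theorem and Hida's control theorem (\cite{Oh}; see \cite[\S7.2]{KLZ}), $H$ is an extension of two $\T_{w,\fm}$-modules, one of them free of rank one. Inertia at $p$ acts on them by characters whose ratio is the $(w-1)$-st power of the cyclotomic character. As $w$ is even, these characters are distinct modulo $p$. So one of them occurs exactly once in $H/\fm H$. By the Eichler--Shimura relation, all constituents of $H/\fm H$ are constituents of the residual representation of $f$. If that representation is irreducible, it follows that $H/\fm H$ is two-dimensional. Otherwise its constituents are two powers of the cyclotomic character, of opposite parity, and one of them occurs once. In both cases one of $H^\pm/\fm H^\pm$ is a line. The corresponding $H^\pm$ is cyclic and faithful, hence free.

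Say $H^+=\T_{w,\fm}x$; the other case is symmetric. Then $\delta^+=\eta1_fx$ with $\eta1_f\in\T_w$. The invariant pairing on $V_\cO^\vee$ under which evaluation at $\omega$ and at $\omega'$ pair to $(\omega-\omega')^n$ is integral, and so is the resulting cup product on $H$. Therefore $(f,f)/\Omega^+\Omega^-\sim\langle\delta^+,\delta^-\rangle=\eta\langle x,\delta^-\rangle\in\eta\cO$.
\end{proof}

\begin{lem}\label{dir}
Fix $m\ge1$. Let $\chi$ be primitive, of conductor divisible by $3$, with $\chi(-1)=(-1)^m$. Then $L(1-m,\chi)$ is integral. If the conductor is a sufficiently large power of $3$, then $L(1-m,\chi)$ and $\pi^{-m}\Gamma(m)L(m,\chi)$ are units.
\end{lem}

\begin{proof}
The first assertion is Carlitz's theorem on generalized Bernoulli numbers. Washington \cite{Wa} proved that, for fixed $\chi_0$, the value $L(0,\chi_0\chi)$ is a unit for almost all $\chi$ of $3$-power conductor with $\chi_0\chi$ odd. Take for $\chi_0$ the $(m-1)$-st power of the Teichm\"uller character, and apply the Kummer congruences and the functional equation. The Euler factors at $p$ that intervene are units when the conductor is large.
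\end{proof}

\subsection{Hecke algebras}\label{ss:hecke}

Write $[\beta]$ for the operator of the double coset $\Gamma^{(2)}\beta\Gamma^{(2)}$, always normalized so that scalar matrices act trivially. Put
\[
T(\ell)=\ell^{w/2-2}[\diag(1,1,\ell,\ell)],\qquad T^*(\ell)=\ell^{k+j-3}\bigl([\diag(1,\ell,\ell^2,\ell)]+1-\ell^2\bigr).
\]
The spinor Hecke polynomial is then
\[
1-T(\ell)X+\bigl(\ell^{k-2}T^*(\ell)+2\ell^{w-1}\bigr)X^2-\ell^{w-1}T(\ell)X^3+\ell^{2w-2}X^4.
\]
Let $\cR$ be the polynomial ring over $\cO$ in all $T(\ell)$ and $T^*(\ell)$, including $\ell=p$. Let $\T$ be its image in $\mathrm{End}(\mathcal S_{k,j})$. For normalized eigenforms $f'\in M_w(\Gamma)$ and $g\in M_{j+2}(\Gamma)$, define a character $\theta_{f',g}$ of $\cR$ by
\[
T(\ell)\mapsto a(\ell;f')+\ell^{k-2}a(\ell;g),\qquad T^*(\ell)\mapsto a(\ell;f')a(\ell;g).
\]
The character $\theta=\theta_{f,G}$ sends the spinor Hecke polynomial to the right side of \eqref{harder}.

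Let $\T'_h$ be the Hecke algebra of $M_h(\Gamma)$, and let $\xi_h$ be the numerator of $\zeta(1-h)$. Then
\begin{equation}\label{xi}
\xi_h1_{G_h}\in\T'_h .
\end{equation}
To see this, recall that $\T'_h$ is dual to the lattice of forms $g$ with $a(m;g)\in\cO$ for $m\ge1$, and that $1_{G_h}$ corresponds to $g\mapsto2a(0;g)/\zeta(1-h)$. By \cite[\S1]{Se} and von Staudt's theorem, the denominator of $a(0;g)$ divides that of $\zeta(1-h)$. We put $\xi=\xi_{j+2}$.

\begin{lem}\label{sep}
There is $t_0\in\cR$ with $\theta(t_0)=\eta\xi$ and $\theta_{f',g}(t_0)=0$ for every $(f',g)\ne(f,G)$ with $f'$ cuspidal.
\end{lem}

\begin{proof}
The formulas for $\theta_{f',g}$ define a map $\cR\to A=\T_w\otimes\T'_{j+2}$. It suffices to show that its image contains the local factor of $A$ at $(f,G)$, since that factor contains $\eta1_f\otimes\xi1_G$. Let $\phi_0:A\to\F$ be given by $(f,G)$. By Nakayama's lemma, it is enough to prove that a homomorphism $\phi:A\to\overline\F[\varepsilon]/(\varepsilon^2)$ which agrees with $\phi_0$ on $\cR$ equals $\phi_0$.

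Since $k\ge3$, the operator $T(p)$ shows that $\phi=\phi_0$ on $T_p\otimes1$. So $\phi\bmod\varepsilon$ comes from a pair $(f',g)$ with $a(p;f')\equiv a(p;f)$. Use arithmetic Frobenius elements, and let $\chi_p$ be the cyclotomic character modulo $p$. Up to semisimplification,
\[
\overline\rho_{f'}+\chi_p^{k-2}\overline\rho_g=\overline\rho_f+\chi_p^{k-2}+\chi_p^{k+j-1}.
\]
Suppose that $\overline\rho_{f'}$ is reducible. Then $f'$ is ordinary, by Fontaine's theorem in case (A). Hence $\overline\rho_{f'}=1+\chi_p^{w-1}$ and $a(p;f')\equiv1$. Thus $f'$ has the eigenvalues of $G_w$ modulo $\fp$, and $p\mid\zeta(1-w)$ by \eqref{xi}. Under (A) or (B), $p-1$ then divides neither $k-2$ nor $k+j-1$. It follows that in every case neither $\chi_p^{k-2}$ nor $\chi_p^{k+j-1}$ occurs in $\overline\rho_{f'}$. So $\overline\rho_{f'}=\overline\rho_f$, and it has no constituent in common with $\chi_p^{k-2}\overline\rho_g$.

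Let $t_1,t_2$ be the two-dimensional pseudocharacters with Frobenius values $\phi(T_\ell\otimes1)$ and $\ell^{k-2}\phi(1\otimes T_\ell)$. Their $\varepsilon$-parts are $d$ and $-d$ for some linear form $d$ on the group ring over $\overline\F$. Choose $x$ in this ring acting as $0$ on $\overline\rho_f^{\,ss}$ and as $1$ on the two characters. The Cayley--Hamilton identity for $t_1$ shows that $x^2$ is a multiple of $\varepsilon$ modulo $\ker t_1$. So $x^4\in\ker t_1$, and likewise $(1-x)^4\in\ker t_2$. These two elements generate the unit ideal, so $d=0$.

Only $1\otimes T_p$ remains. If $f$ is ordinary, its image is determined by $T^*(p)$. Otherwise $j+2<p-1$, so $q\,d/dq$ is injective on forms of weight $j+2$ modulo $p$. Then the $T_\ell$ with $\ell\ne p$ generate $\T'_{j+2}$.
\end{proof}

\section{Twisted critical values modulo $\fp$}\label{s:nv}

\begin{prop}\label{nv}
For infinitely many $r$, we have $\ord L^{\alg}(s,f\otimes\chi)\le0$ for all $1\le s\le w-1$ and all primitive $\chi$ modulo $3^r$.
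\end{prop}

In this section we adjoin the cube roots of unity to $K$. Let $3^\nu$ be the number of $3$-power roots of unity in $K$. Fix $s$, a sign, and $\varphi=\varphi^\pm$. Choose $c\ge1$ such that the values of $p^c\varphi$ on $V_\cO$ lie in $\fp$. Let $V_s\subset V_\cO$ be spanned by the $u^{w-1-s}v^{s-1}$, where $(u,v)$ runs over the bases of $\Z_p^2$.

Put $(\varphi|\beta)\{x,y\}(R)=\varphi\{\beta x,\beta y\}(\beta R)$. Let $\phi$ be an $\cO$-linear combination of the $\varphi|\beta$ with $\beta\in\GL_2(\Z[1/3])$. For large $a$, the map $\gamma\mapsto\phi\{x,\gamma x\}$ is a homomorphism
\[
\Gamma(3^ap^c)\longrightarrow\mathrm{Hom}(V_s,K/\fp)
\]
that does not depend on $x$. Call $\phi$ \emph{null} if this homomorphism vanishes for some $a$. Null symbols form a module stable under $\GL_2(\Z[1/3])$. For $\zeta^{3^\nu}=1$, put
\[
\varphi_\zeta=\sum_{i\bmod3^\nu}\zeta^i\,\varphi|\bn(i/3^\nu).
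\]
This symbol is invariant under $\Gamma_1(9^\nu)$, and $\varphi_\zeta|\bn(i/3^\nu)=\zeta^{-i}\varphi_\zeta$.

\begin{lem}\label{ihara}
If $\zeta$ has order $3^\nu$, then $\varphi_\zeta$ is not null.
\end{lem}

\begin{proof}
Suppose that it is. An element of $\Gamma$ congruent to $\diag(x,x^{-1})$ modulo $9^\nu$ carries $\varphi_\zeta$ to $\varphi_{\zeta^{x^2}}$, and $\diag(-1,1)$ carries it to $\pm\varphi_{\zeta^{-1}}$. So $\varphi_{\zeta'}$ is null for every $\zeta'$ of order $3^\nu$. By Fourier inversion, $\varphi|\bn(1/3)-\varphi$ is null.

The principal congruence subgroup $\Delta$ of level $p^c$ in $\SL_2(\Z[1/3])$ is the amalgam of $\Delta_0=\Gamma(p^c)$ and a conjugate $\Delta_1$. The latter is generated by $\Delta_0\cap\Delta_1$ and $\bn(p^c/3)$. The homomorphism attached to $\varphi$ is defined on $\Delta_0$. By the previous paragraph, its restriction to some normal subgroup of $\Delta_1$ of index $2^a3^b$ is invariant under $\Delta_1$. This index is prime to $p$, so the homomorphism extends to $\Delta_1$, compatibly on $\Delta_0\cap\Delta_1$, and hence to $\Delta$. By the congruence subgroup property \cite{Se2}, it vanishes on a congruence subgroup. A coboundary over $K$ also vanishes modulo $\fp$ on a congruence subgroup. So the reduction $\bar\delta\ne0$ of $\delta^\pm$ has the property that $\bar\delta(\gamma)$ kills $V_s$ for all $\gamma$ in some congruence subgroup.

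Let $I$ be the image of $V_\F$ in the functions on the dual of $\F_p^2$. Let $S\subset I$ be spanned by the $u^n$ with $u\in\F_p^2$. Then $S\simeq\Sym^{n_0}(\F^2)$ with $1\le n_0\le p-1$. If $p>w$, then $V_\F=I=S$. In general, a matrix of determinant $p$ kills $\ker(V_\F\to I)$ and maps $I$ into $S$. Hence the maps
\[
H^1(\Gamma,V_\F^\vee)\longleftarrow H^1(\Gamma,I^\vee)\longrightarrow H^1(\Gamma,S^\vee)
\]
are isomorphisms on ordinary parts. In either case $\bar\delta$ gives a non-zero class $\delta_S\in H^1(\Gamma,S^\vee)$.

The image of $V_s$ in $I$ contains $S$. This is clear if $s=1$ or $s=w-1$. Otherwise the function $X^{w-1-s}Y^{s-1}$ vanishes on $Y=0$, and its unipotent translates span $Y^n$, because the translates of a non-zero $\F$-valued function on $\F_p$ span the constants. So $\delta_S$ vanishes on a congruence subgroup. It also vanishes on $U$, since $H^1(U,S^\vee)$ is dual to $S^U=\F e_1^n$ and $f$ is cuspidal.

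The kernel of $\delta_S$ on $\Gamma(p)$ is now a normal congruence subgroup of $\Gamma$ containing $\bn(p)$. By Wohlfahrt's theorem it is $\Gamma(p)$. Thus $\delta_S$ is inflated from $\SL_2(\F_p)$ and vanishes on a Sylow $p$-subgroup. This forces $\delta_S=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{nv}]
Fix also $\zeta$ of order $3^\nu$. Call $(u,v)$ an \emph{$r$-pair} if $u,v\in\Z^2$, $u\equiv v\equiv e_1\bmod9^\nu$ and $\det(u,v)=3^r$. Put $[u,v]=\varphi_\zeta\{u,v\}(u^{w-1-s}v^{s-1})$.

Let $r\ge2\nu$. Let $\chi$ be primitive modulo $N=3^r$, with $(-1)^s\chi(-1)=\pm$ and $\bar\chi(1+3^{r-\nu})=\zeta$. The trace of $\bar\chi(y)$ from $K(\chi)$ to $K$ vanishes unless $y\equiv\pm1\bmod3^{r-\nu}$. By \eqref{Lalg}, for $x\equiv1\bmod9^\nu$ we get
\[
\mathrm{Tr}_{K(\chi)/K}\bigl(\chi(x)L^{\alg}(s,f\otimes\chi)\bigr)\sim[e_1,{}^t(x,N)].
\]
Every $r$-pair is $\Gamma_1(9^\nu)$-equivalent to a pair of this form. So $\ord L^{\alg}(s,f\otimes\chi)\le0$ as soon as $[u,v]\notin\fp$ for one $r$-pair. Put $r_0=4\nu+1$. We find such a pair for $r=r_0+h$ whenever $h>0$ is sufficiently divisible. This suffices, because there are only finitely many triples $(s,\pm,\zeta)$.

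Let $(u,v)$ be an $r_0$-pair such that $3^{2\nu+2}$ divides neither $u_2$ nor $v_2$. Put $R=u^{w-1-s}v^{s-1}$ and
\[
x=3^{r_0}(3^h-1)/(u_2v_2).
\]
For sufficiently divisible $h$ we have $x\in\frac13p^c\Z$. Then $(\bn(x)u,v)$ is an $(r_0+h)$-pair, and
\begin{equation}\label{key}
[\bn(x)u,v]\equiv[u,v]+(1-\zeta^{-3^\nu x})\,\varphi_\zeta\{\infty,u\}(R)\pmod\fp .
\end{equation}

Now let $(u,v)$ run over the $\Gamma(3^{2\nu+2})$-orbit of $\bigl({}^t(1,3^{2\nu+1}),{}^t(1,3^{2\nu+1}+3^{r_0})\bigr)$. The corresponding polynomials $R$ span $V_s$. If $\varphi_\zeta\{\infty,u\}(R)\in\fp$ for all these pairs, then $\varphi_\zeta\{u,\gamma u\}(R)\in\fp$ for all $\gamma\in\Gamma(3^{2\nu+2}p^c)$, contrary to Lemma~\ref{ihara}. So we may fix a pair with $\varphi_\zeta\{\infty,u\}(R)\notin\fp$.

For this pair $x$ has denominator exactly $3$, so the last term of \eqref{key} is not in $\fp$. For its translate by $\sm10{9^\nu}1$, the value $[u,v]$ is unchanged and $x$ is an integer, so the last term is zero. We obtain two $(r_0+h)$-pairs with different values modulo $\fp$, and one of these values is non-zero.
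\end{proof}

\section{Principal parts along Humbert surfaces}\label{s:pp}

\subsection{The Hecke module of principal parts}

Write $Z=\sm\tau zz{\tau'}\in\HH_2$, and let $\rho={\det}^{4-k}\Sym^n$ act on $V$. For $\sigma=\sm ABCD\in\GSp_2(\Q)$ with similitude $\nu>0$, put
\[
(F|\sigma)(Z)=\nu^{(j+4)/2}\rho(CZ+D)^{-1}F(\sigma Z).
\]
A \emph{principal part} is a global section of the sheaf of $V$-valued meromorphic functions on $\HH_2$ modulo holomorphic ones. Let $g,h$ be holomorphic elliptic modular forms of any level and of weights $a-k+3$ and $b-k+3$, where $a+b=n$. Put
\[
\Pi(g,h)=\frac i{2\pi z}\,g(\tau)h(\tau')\,e_1^ae_2^b .
\]
A pair $(\beta_1,\beta_2)$ of rational matrices of determinant $\nu>0$ acts on $\HH_2$ through the standard embedding. To first order it sends $z$ to $\nu z/(c_1\tau+d_1)(c_2\tau'+d_2)$. Hence
\begin{equation}\label{equiv}
\Pi(g,h)|(\beta_1,\beta_2)=\Pi(g|\beta_1,h|\beta_2),
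\end{equation}
where the elliptic slash operators are normalized so that positive scalars act trivially.

Let $\sP$ be spanned by the locally finite sums $\sum_{\gamma\in\Gamma'\backslash\Gamma^{(2)}}\Pi(g,h)|\sigma\gamma$. Here $\Gamma'$ has finite index in $\Gamma^{(2)}\cap\sigma^{-1}(\Gamma\times\Gamma)\sigma$ and fixes $\Pi(g,h)|\sigma$. Let $\sP_0\subset\sP$ consist of the principal parts of $\Gamma^{(2)}$-invariant meromorphic functions. Then $\sH=\sP/\sP_0$ is an $\cR$-module.

\begin{prop}\label{coh}
The module $\sH$ is finite-dimensional and semisimple. Each character occurring in it is of one of the following types:
\begin{enumerate}
\item the character of an eigenform in $\mathcal S_{k,j}$;
\item $\theta_{f',g}$ with $f'\in S_w(\Gamma)$ and $g\in M_{j+2}(\Gamma)$;
\item $\theta_{G_w,G}$, and this only if $k=3$.
\end{enumerate}
The characters $\theta$ and $\theta_{G_w,G}$ have multiplicity at most one.
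\end{prop}

\begin{proof}
Let $\mathcal W$ be the bundle defined by $\rho$ on the analytic orbifold $\mathcal A_2=\Gamma^{(2)}\backslash\HH_2$. The connecting homomorphism embeds $\sH$ in $H^1(\mathcal A_2,\mathcal W)$. We claim that its image comes from the canonical extension $\mathcal W^{\mathrm{can}}$ to a toroidal compactification.

Let $g,h$ have level $N\ge3$. In Igusa's compactification of level $N$, the closure of the image of $\{z=0\}$ is $X(N)\times X(N)$ \cite{Ya}. At the boundary it has the local equation $\e(z/N)=1$, and $\mathcal W^{\mathrm{can}}$ is generated by constant sections. Since $g$ and $h$ are holomorphic at the cusps, $\Pi(g,h)$ extends to a principal part of $\mathcal W^{\mathrm{can}}$ along this closure. It therefore defines a class in $H^1(\mathcal W^{\mathrm{can}})$. Translation by $\sigma$ and traces act on these groups compatibly with restriction to the open part \cite{Hr}. This proves the claim.

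By \cite[Theorem~VI.5.5]{FC}, the level-one group $H^1(\mathcal W^{\mathrm{can}})$ is $\mathrm{gr}_F^{k+j-1}H^3(\mathcal A_2,\mathbb V_{k+j-3,k-3})$. This cohomology is determined in \cite[Theorem~2.1 and \S4]{Pe}, with the Eisenstein part taken from \cite{Ha2}. Since $j>0$, the inner part consists of the eigensystems of $\mathcal S_{k,j}$ and the endoscopic systems $\theta_{f',g}$ with $f'$ and $g$ cuspidal. The Eisenstein part of this graded piece is dual to the terms of Tate type $\Q(2-k)$ in $H^3_c$. It consists of one class $\theta_{f',G}$ for each primitive $f'\in S_w(\Gamma)$, together with one class $\theta_{G_w,G}$ if $k=3$. The inner part is semisimple and satisfies the Ramanujan bound $4\ell^{(w-1)/2}$ for $T(\ell)$. The Eisenstein characters violate this bound and are pairwise distinct. The proposition follows.
\end{proof}

We write $P^\theta$ for the $\theta$-component of the class of $P$ in $\sH$.

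\subsection{Wall crossing}

The polar surface of $\Pi(g,h)|\sigma$ has a primitive integral equation
\[
\alpha_0\det Z+\alpha_1\tau+\alpha_2z+\alpha_3\tau'+\alpha_4=0,
\]
whose discriminant is invariant under $\Gamma^{(2)}$. Put $Y=\mathrm{Im}\,Z$. If $\alpha_0\ne0$, the equation reads $\det(Z-S)=\mathrm{const}$ with $S$ real. Since $|\det(Z-S)|\ge\det Y$, the discriminant then bounds $\det Y$ on the surface. If $\alpha_0=0$, then $\sigma$ is the product of an element of $\Gamma\times\Gamma$ and a block upper triangular matrix. We call such terms \emph{linear}. By \eqref{equiv} they have the form
\begin{equation}\label{linear}
\det(A)^{4-k}\,\frac{i\,g'(Z[u]+s_1)\,h'(Z[v]+s_3)}{2\pi(Z[u,v]+s_2)}\,u^av^b,\qquad A=(u,v)\in\GL_2(\Q),\quad s_i\in\Q .
\end{equation}

Identify $Y$, up to scalars, with the point $\omega\in\HH$ for which $Y[u]$ is proportional to $|u_1-u_2\omega|^2$. The \emph{wall} $Y[u,v]=0$ is the geodesic joining the cusps $u$ and $v$. A given $P\in\sP$ has finitely many walls modulo $\Gamma$. So its walls are locally finite, and the non-vertical ones have bounded radius. For large $\det Y$, all poles of $P$ lie above walls.

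The boundary values of $i/2\pi z$ from the two sides of the real axis differ by the Dirac measure. So the boundary values of $P$ on a wall differ by a measure in $\mathrm{Re}\,Z$. We expand it as $\sum_TJ(T)\e(\tr TZ)$, with $T$ half-integral, and call $J(T)$ the \emph{jump} at $T$. Suppose that \eqref{linear} is fixed by a rank-two group $\Sigma$ of integral translations $S$ with $S[u,v]=0$. Let $\mathrm{vol}(\Sigma)$ be the covolume of $\{(S[u],S[v]):S\in\Sigma\}$. By Poisson summation, the sum of \eqref{linear} over all integral translations modulo $\Sigma$ has jump
\begin{equation}\label{jump}
\frac{\mathrm{vol}(\Sigma)}{|\det A|^3}\det(A)^{4-k}\,a(t_1;g')\,a(t_3;h')\,\e(s_1t_1+s_2t_2+s_3t_3)\,u^av^b
\end{equation}
at $T=A\sm{t_1}{t_2/2}{t_2/2}{t_3}{}^tA$, as $Y[u,v]$ becomes positive. It vanishes unless $t_1,t_3\ge0$. In particular, \emph{no wall with a non-zero jump at $T$ meets the region $\tr(TY)<0$.}

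For $\omega,\omega'$ off the walls, let $c_T(\omega,\omega')\in V$ be the sum of the jumps at $T$ along a path from $\omega'$ to $\omega$. Then $c_{\gamma T{}^t\gamma}(\gamma\omega,\gamma\omega')=\gamma c_T(\omega,\omega')$ for $\gamma\in\Gamma$. If $P$ is the principal part of an invariant function $F$, then $F$ has Fourier coefficients $c_T^F(\omega)$ in each chamber, for large $\det Y$, and
\[
c_T(\omega,\omega')=c^F_T(\omega)-c^F_T(\omega').
\]
We call $P$ \emph{integral} if all $c_T(\omega,\omega')$ are integral.

\begin{lem}\label{int}
The ring $\cR$ preserves integral principal parts, and $\T$ is finite over $\cO$.
\end{lem}

\begin{proof}
With block upper triangular coset representatives $\sm AB0D$, the Hecke operators act on the $c_T$ by the usual formulas for Fourier coefficients. Only $\ell=p$ needs checking.

The operator $T(p)$ carries the factor $p^{k+j-1}\rho(D)^{-1}$. For $D$ with elementary divisors $(1,1)$, $(1,p)$, $(p,p)$, the denominators of $\rho(D)^{-1}$ are $1$, $p^{k+j}$, $p^{j+4}$. The sums over $B$ are character sums over groups of orders $1$, $p$, $p^3$. This leaves the factors $p^{k+j-1}$, $1$, $p^{k-2}$.

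The double coset in $T^*(p)$ carries the factor $p^{k+2j+1}\rho(D)^{-1}$. For $D$ of types $(1,p)$, $(p,p)$, $(p,p^2)$, the denominators are $p^{k+j}$, $p^{j+4}$, $p^{k+2j+4}$. In the last case $B$ runs over a group of order $p^3$. So all terms are integral.

The same calculation applies to ${\det}^k\Sym^j$. Hence $\cR$ preserves the lattice of forms in $\mathcal S_{k,j}$ with Fourier coefficients over $\cO$.
\end{proof}

For an oriented wall $C$, let $J_C\in V$ be the jump at $T=0$ from right to left. Define
\[
\partial(P)=\sum_{C\bmod\Gamma}\int_Cf(\omega)J_C(\omega)\,d\omega .
\]
Up to a fixed non-zero constant, this is the cup product of the compactly supported class of $f$ with the class $[c_0]\in H^1(\Gamma,V)$ of $\gamma\mapsto c_0(\gamma\omega,\omega)$. The class $[c_0]$ vanishes for $P\in\sP_0$. By the calculation in Lemma~\ref{int}, $T(\ell)$ acts on it as $\ell^{k+j-1}+T_\ell+\ell^{k-2}$. Hence $\partial$ is a linear form on $\sH$, and $\partial(P)=\partial(P^\theta)$.

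\subsection{Two constructions}

Let $x,y\in\Z^4$ be rows with symplectic product $\langle x,y\rangle=m>0$. Choose $\sigma_{x,y}\in\GSp_2(\Q)$ with first and third rows $x$ and $y$. By \eqref{equiv}, $\Pi(G,1)|\sigma_{x,y}$ depends only on the lattice $\Z x+\Z y$. Summing over these lattices, put
\[
\cE_m=m^{w/2-2}\sum_{\langle x,y\rangle=m}\Pi(G,1)|\sigma_{x,y}\in\sP .
\]

\begin{lem}\label{Em}
\begin{enumerate}
\item If $\ell\nmid m$, then $\cE_{m\ell}=\cE_m|\bigl(T(\ell)-\ell^{k-2}-\ell^{k+j-1}\bigr)$.
\item The jumps of $\cE_m$ are indexed by the triples $\pm(u,v,u')$ of vectors in $\Z^2$ with $\det(u,v)=m$. Such a triple contributes
\[
a(\det(u',v);G)\,u^{k+j-1}v^{k-3}
\]
at $T=\frac12(u\,{}^tu'+u'\,{}^tu)$, as $Y[u,v]$ becomes positive.
\item $\partial(\cE_1)\sim\zeta(-1-j)\Lambda(k+j,f)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The cosets in $T(\ell)$ correspond to the Lagrangian planes of $\F_\ell^4$. A lattice $L=\Z x+\Z y$ with $\langle x,y\rangle=m\ell$ occurs in $\cE_m|T(\ell)$ once for each such plane containing its image. If the image has dimension two, there is one plane. If it has dimension one, there are $1+\ell$, and $L$ has index $\ell$ in exactly one sublattice of $\Z^4$. Dimension zero is impossible because $\ell\nmid m$. Now $\sum_\beta G|\beta=\ell^{-j/2}(1+\ell^{j+1})G$, where $\beta$ runs over the cosets of determinant $\ell$. By \eqref{equiv}, $\cE_m|T(\ell)=\cE_{m\ell}+\ell^{k-2}(1+\ell^{j+1})\cE_m$.

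(2) The linear terms have $x=({}^tu,{}^tb)$ and $y=(0,0,v_2,-v_1)$, with $\det(u,v)=m$. Here $b\in\Z^2$ is taken modulo $v^\perp={}^t(v_2,-v_1)$, and $(x,y)$ up to sign. The term, including the factor $m^{w/2-2}$, is
\[
\frac{i\,G\bigl({}^tu(Zu+b)/m\bigr)}{2\pi\,{}^tv(Zu+b)}\,u^{k+j-1}v^{k-3}.
\]
Sum over $b$ and unfold the integral for the coefficient of $\e(Z[u,u'])$ in the jump. The $l$-th coefficient of $G$ is multiplied by $\int_0^1\e\bigl(s(l-{}^tu'v^\perp)\bigr)ds$, and ${}^tu'v^\perp=\det(u',v)$.

(3) The pairs $(u,v)$ of determinant $1$ form one $\Gamma$-orbit. So $\partial(\cE_1)\sim\zeta(-1-j)\int_0^{i\infty}f(\omega)\omega^{k-3}d\omega$. Apply the functional equation, and note that the Euler product of $f$ converges absolutely at $k+j$.
\end{proof}

\begin{lem}\label{P}
There is an integral $P\in\sP$ with $\ord(\partial(P)/\Omega^{(-1)^k})\le0$. All its terms have $a,b\ge1$, and its class has no $\theta_{G_w,G}$-component.
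\end{lem}

\begin{proof}
Take a large $N=3^r$ as in Proposition~\ref{nv} and an even primitive $\psi$ modulo $N$. Put
\[
g=\frac12\sum_{\substack{(c,d)=1\\N^2\mid c}}\frac{\psi(d)}{(c\tau+d)^j}=1+\frac2{L(1-j,\bar\psi)}\sum_{d,d'\ge1}\bar\psi(d)d^{j-1}q^{Ndd'},
\]
with Hecke summation in weight two. Define $h$ in the same way with $(2,\bar\psi)$ in place of $(j,\psi)$. By Lemma~\ref{dir} and the $q$-expansion principle, $g$ and $h$ are integral at all cusps. Let $\sigma_x=\diag({}^t\bn(x/N),\bn(x/N)^{-1})$. The group $\Gamma'=\sigma_1^{-1}(\Gamma(N^2)\times\Gamma(N^2))\sigma_1$ lies in $\Gamma^{(2)}$. Set
\[
P=\sum_{\gamma\in\Gamma'\backslash\Gamma^{(2)}}\Pi(g,h)|\sigma_1\gamma,\qquad\text{so that }(a,b)=(k+j-3,k-1).
\]
Each linear term has $A\in\GL_2(\Z[1/3])$ and $\mathrm{vol}(\Sigma)=N^4$. So $P$ is integral by \eqref{jump}.

The group $\Gamma^{(2)}$ is transitive on rational Lagrangian planes. Hence the linear terms, modulo the integral Siegel parabolic subgroup, correspond to pairs of cusps of $\Gamma(N^2)$. The stabilizer of such a term is $\Sigma$. The constant terms of $g$ and $h$ vanish except at the cusps $\gamma_x\infty$, where $\gamma_x\equiv\diag(x,x^{-1})\bmod N^2$. There they equal $\psi(x)$ and $\bar\psi(x)$. If $x'y\equiv x\bmod N$, then $\sigma_1^{-1}(\gamma_x,\gamma_y)\sigma_{x'}\in\Gamma^{(2)}$. So the pair $(\gamma_x\infty,\gamma_y\infty)$ gives the term $\psi(x')\Pi(g,h)|\sigma_{x'}$. The element $\diag(-1,1)$ of the Levi factor $\GL_2(\Z)$ replaces $x'$ by $-x'$. Therefore
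\[
\partial(P)\sim\sum_{x\bmod N}\psi(x)\int_{x/N}^{i\infty}f(\omega)(\omega-x/N)^{k-1}d\omega\sim\Lambda(k,f\otimes\bar\psi),
\]
and Proposition~\ref{nv} gives the bound.

Finally, let $k=3$. Restricting $[c_0]$ to $U$ gives the linear form $\epsilon(c_0(\omega+1,\omega))$ on $\sH$, whose eigenvalues are those of $\theta_{G_w,G}$. For high $\omega$ it involves only vertical walls. It is non-zero on $\cE_1$ by Lemma~\ref{Em}(2), and zero on $P$ because $a,b\ge1$. Multiplicity one in Proposition~\ref{coh} gives the last assertion.
\end{proof}

\section{An integral linear form}\label{s:lin}

Fix a large $N=3^r$ as in Proposition~\ref{nv} and a primitive $\chi$ modulo $N$ with $\chi(-1)=(-1)^k$. Put $t=N^2$. From now on $r$ denotes a Fourier index: we write $T=\sm l{r/2}{r/2}t$ and $D=r^2-4lt$. For $r$ modulo $2t$, let $\vartheta_r=\sum_{r'\equiv r\,(2t)}q^{r'^2/4t}\e(r'z)$.

\subsection{An Eisenstein series of half-integral weight}

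\begin{lem}\label{eis}
There is a holomorphic modular form $(E_r)_{r\bmod2t}$ of weight $\kappa+\frac12$, for the same Weil representation as $(\vartheta_r)$, whose expansion $E_r=\sum_lE(l,r)q^{D/4t}$ has the following properties.
\begin{enumerate}
\item The coefficients with $D=0$ are $E(x^2,2Nx)=\chi(x)$.
\item $E_{-r}=(-1)^\kappa E_r$, and $E_r+E_{r+2t/3}+E_{r+4t/3}=0$ if $3\mid r$.
\item All $E(l,r)$ are integral, and $E(0,1)$ is a unit.
\item $\sum_{d\mid m}d^{\kappa-1}E(0,m/d)=E(0,1)\sum_{dd'=m}\chi(d)\bar\chi(d')d'^{\,2\kappa-1}$ for $m\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
Take the Eisenstein series attached to the constant term (1), with Hecke summation if $\kappa=1$. Poisson summation, as in \cite[\S2]{EZ}, gives for $D>0$
\begin{gather*}
E(l,r)=C\,D^{\kappa-1/2}\sum_{c\ge1}\frac{K_c}{c^{\kappa+1}},\qquad
C=\frac{(-2\pi i)^{\kappa+1/2}(-2it)^{-1/2}}{\Gamma(\kappa+\frac12)(4t)^{\kappa-1/2}}\sim\frac{\pi^\kappa\Gamma(\kappa)}{\Gamma(2\kappa)},\\
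K_c=\sum_{d\in(\Z/c)^\times}\ \sum_{y\bmod Nc}\chi(y)\,\e\Bigl(\frac{d^{-1}y^2+ld}c+\frac{ry}{Nc}\Bigr).
\end{gather*}
Choose $d$ prime to $3$ and replace $y$ by $dy$. The summand becomes $\chi(dy)\e(dQ(y)/Nc)$, where $Q(y)=Ny^2+ry+Nl$ has discriminant $D$. Separate the prime $3$ by the Chinese remainder theorem. Away from $3$ we obtain the twist by $\chi$ of the series evaluated in \cite[\S2]{EZ}. Thus
\begin{equation}\label{dirser}
\sum_{c\ge1}\frac{K_c}{c^{s+1}}=\frac{L_D(s)}{L(2s,\chi^2)}\sum_{i\ge0}\frac{K_{3^i}}{3^{i(s+1)}}.
\end{equation}
Here $L_0(s)=L(2s-1,\chi^2)$. For $D=D_0m^2\ne0$ with $D_0$ fundamental or $1$,
\[
L_D(s)=L(s,\chi\chi_{D_0})\sum_{dd'\mid m}\mu(d)\,\chi\chi_{D_0}(d)\,d^{-s}\,\chi^2(d')\,d'^{\,1-2s}.
\]
At $3$, evaluating the Gauss sum in $d$ gives
\[
K_{3^i}=\mathfrak g(\chi)\,w_i\sum_{y\bmod3^iN}\chi(y)\bar\chi\bigl(Q(y)/3^i\bigr),\qquad w_0=\frac3{2N},\quad w_i=\frac{3^i}N\ \ (i\ge1).
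\]
This is integral, and it vanishes for large $i$. Indeed, only $y$ close to a $3$-adic root of $Q$ then contribute. Near such a root $\chi(y)$ is constant, and we are summing $\bar\chi$, or $\bar\chi^2$ at a double root, over all units.

Since $\chi^2\ne1$, the series \eqref{dirser} is holomorphic at $s=\kappa$ for every $D$. The archimedean factors for $D\le0$ vanish there. So when $\kappa=1$, Hecke summation introduces no further terms. This proves holomorphy and (1).

The first identity in (2) follows from $y\mapsto-y$. For the second, replacing $r$ by $r+2t/3$ with $D$ fixed replaces $Q(y)$ by $Q(y+N/3)$, and $\sum_{i\bmod3}\chi(y+iN/3)=0$.

For (3), the functional equation gives
\[
D_0^{\kappa-1/2}\pi^{-\kappa}\Gamma(\kappa)L(\kappa,\chi\chi_{D_0})\sim L(1-\kappa,\bar\chi\chi_{D_0}).
\]
The factor $m^{2\kappa-1}$ clears the denominators in the divisor sum of $L_D(\kappa)$. Integrality now follows from Lemma~\ref{dir}.

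Finally let $l=0$ and $r>0$. For $3\nmid y$, the summand of $K_{3^i}$ is $\bar\chi((Ny+r)/3^i)$. Shifting $y$ by $3^{i-1}$, we find
\[
K_1=\mathfrak g(\chi)\bar\chi(r),\qquad K_3=-3\mathfrak g(\chi)\bar\chi(r/3),\qquad K_{3^i}=0\quad(i\ge2).
\]
Hence $E(0,1)\sim L(1-\kappa,\bar\chi)/L(1-2\kappa,\bar\chi^2)$ is a unit, and
\[
\sum_{r\ge1}E(0,r)r^{-s}=E(0,1)\frac{L(s,\chi)L(s-2\kappa+1,\bar\chi)}{\zeta(s-\kappa+1)}.
\]
This is (4).
\end{proof}

\subsection{Construction of the linear form}

Let $P\in\sP$. For each $T$, let $\omega_T$ be a point above all non-vertical walls, immediately to the right of the line $\mathrm{Re}\,\omega=r/2t$.

If $D>0$, the region $\tr(TY)<0$ is the half-disc with centre $r/2t$ and radius $\sqrt D/2t$. Choose $\omega'$ in it and put $b_P(T)=\epsilon(c_T(\omega_T,\omega'))$. This does not depend on $\omega'$, and it vanishes for large $D$.

Next consider the matrices $T'=v\,{}^tv$ with $v$ primitive. There are functions $c_{T'}(\omega)$ such that
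\begin{equation}\label{rankone}
c_{T'}(\omega)-c_{T'}(\omega')=c_{T'}(\omega,\omega'),\qquad c_{\gamma T'{}^t\gamma}(\gamma\omega)=\gamma c_{T'}(\omega)\quad(\gamma\in\Gamma).
\end{equation}
Indeed, it suffices to solve $(\gamma-1)c=c_{T'}(\gamma\omega,\omega)$ for one $v$, a generator $\gamma$ of its stabilizer, and one $\omega$ near the cusp $v$. A horocycle from $\omega$ to $\gamma\omega$ crosses only walls ending at $v$. By \eqref{jump} their jumps at $T'$ are divisible by $v$, since a non-constant form has positive weight. The multiples of $v$ form $(\gamma-1)V$, so a solution exists. The functions $c_{T'}$ are unique up to adding $C'v^n$, with $C'$ independent of $v$. For $T=v\,{}^tv$ with $v={}^t(x,N)$ and $3\nmid x$, put $b_P(T)=\epsilon(c_T(\omega_T))$.

Now define
\[
\lambda(P)=\sum_{r\bmod2t}\ \sum_{l:\,D\ge0}E(l,r)\,b_P(T).
\]
The sum is finite. It is independent of $C'$, because $\sum_x\chi(x)=0$. Let $\sP'\subset\sP$ be the subspace on which $\epsilon$ kills the jumps across vertical walls at all $T$ with lower right entry $t$. It contains every $P$ whose terms all have $a,b\ge1$.

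\begin{prop}\label{lam}
\begin{enumerate}
\item If $P$ is integral, then $\lambda(P)$ is integral.
\item The form $\lambda$ vanishes on $\sP_0\cap\sP'$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The terms with $D>0$ are integral by Lemma~\ref{eis}(3). Fix $\omega_0$ and write $c_{e_2{}^te_2}(\omega_0)=R(e_1,e_2)$, with $R$ homogeneous of degree $n$. By \eqref{rankone}, the polynomial $R(X+1,1)-R(X,1)$ is integral. So $R(y,1)-R(0,1)$ is integral for $y\in\Z$, and by continuity for $y\in\Z_p$. For $v={}^t(x,N)$, choose $u$ with $(u,v)\in\Gamma$. Modulo integral elements,
\[
b_P(v\,{}^tv)\equiv N^nR(u_2/N,1)\equiv N^nR(0,1).
\]
The right side is independent of $x$, so it disappears in the sum against $\chi$.

(2) Let $P$ be the principal part of $F$. For indefinite $T'$, the coefficient $c^F_{T'}$ has a constant value $c^-_{T'}$ on the region $\tr(T'Y)<0$, and $c^-_{\gamma T'{}^t\gamma}=\gamma c^-_{T'}$. Koecher's argument shows that $c^-_{T'}=0$. Namely, choose $\gamma_0\in\Gamma$ so that the upper left entry of $\gamma_0T'\,{}^t\gamma_0$ is negative, and put $\gamma_i={}^t\bn(i)\gamma_0$. For fixed $Y$, the trace $\tr(\gamma_iT'\,{}^t\gamma_iY)$ tends to $-\infty$ quadratically in $i$. If $c^-_{T'}\ne0$, then $\|\gamma_ic^-_{T'}\|\gg i^{-n}$, and the Fourier series of $F$ at $Y$ diverges.

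We may use $c^F_{T'}$ in \eqref{rankone}. Thus $b_P(T)=\epsilon(c^F_T(\omega_T))$ for every $T$ that occurs in $\lambda$. For large $\mathrm{Im}\,\tau'$, put
\[
\phi(\tau,z)=\int_0^1\epsilon(F)\,\e(-t\tau')\,d(\mathrm{Re}\,\tau').
\]
Since $\epsilon\circ\rho\sm\alpha\beta01=\alpha^{4-k}\epsilon$, this function transforms as a Jacobi form of weight $4-k$ and index $t$. As $P\in\sP'$, its Fourier expansions on the two sides of each vertical wall agree, so it has no poles. Hence $\phi=\sum_rh_r\vartheta_r$, where $h_r=\sum_l\epsilon(c_T^F(\omega_T))q^{-D/4t}$ has weight $\frac72-k$. Then $\sum_rh_rE_r$ is a weakly holomorphic form of weight two for $\Gamma$. Its constant term is $\lambda(P)$, and it vanishes by the residue theorem.
\end{proof}

Choose a linear form $\bar\lambda$ on $\sH$ whose pull-back to $\sP'$ is $\lambda$.

\subsection{The value on the Eisenstein class}

\begin{prop}\label{value}
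We have
\[
\bar\lambda(\cE_1^\theta)\sim\frac{\Lambda(w-1,f\otimes\chi)\,\Lambda(2\kappa,f\otimes\chi)}{(f,f)}.
\]
\end{prop}

\begin{proof}
Throughout the proof $m\equiv1\bmod t$. Write $x_m\approx y_m$ if $x_m-y_m$ is a constant multiple of $\sigma_{j+1}(m)$.

\emph{Step 1: vertical walls and the terms with $D=0$.} In Lemma~\ref{Em}(2), the index is $t=u_2u_2'$, and we normalize $u_2>0$. A vertical wall has $v_2=0$. This forces $u_2=1$, $v_1=-m$ and $\det(u',v)=tm$. So $\epsilon$ kills its jump if $k>3$, and gives $\sigma_{j+1}(t)\sigma_{j+1}(m)$ if $k=3$. In both cases $\cE_m-\sigma_{j+1}(m)\cE_1\in\sP'$. Hence $\bar\lambda(\cE_m)\approx\lambda(\cE_m)$.

If $T=u\,{}^tu$ with $u={}^t(x,N)$ primitive, the jumps are $\sigma_{j+1}(m)u^{k+j-1}v^{\kappa-1}$, where $\det(u,v)=m$. Let $B_\kappa$ be the Bernoulli polynomial. A solution of \eqref{rankone} is
\[
c_T=-\sigma_{j+1}(m)\,u^nB_\kappa(v/u)/\kappa,
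\]
where $v$ is the first vector in the progression $v+\Z u$ with $Y[u,v]>0$. At $\omega_T$, the entry $v_2$ is the least positive solution of $xv_2\equiv m\bmod N$. It does not depend on $m$. So the terms with $D=0$ are $\approx0$.

\emph{Step 2: the terms with $D>0$.} Write $u={}^t(x,A)$, $u'={}^t(x',B)$ and $v={}^t(v_1,d)$. Then $AB=t$, $l=xx'$ and $r=xB+x'A$. The wall contributes to $b_{\cE_m}(T)$ exactly when the midpoint $r/2t$ of $x/A$ and $x'/B$ lies between $x/A$ and $v_1/d$. It does so with the sign of $d$.

Let $d>0$. The conditions $\det(u,v)>0$ and $\det(u',v)\ge0$ say that $v_1/d<x/A$ and $v_1/d\le x'/B$. So the wall contributes exactly when $xB>x'A$. Changing the signs of $x,x',d$ shows, by Lemma~\ref{eis}(2), that $d<0$ gives the same total. Hence
\[
\lambda(\cE_m)\approx2\sum_{AB=t}A^{k+j-1}\sum_{(x,x')}\ \sum_{\substack{d\ge1,\ v_1\in\Z\\xd-Av_1=m}}a(x'd-Bv_1;G)\,d^{\kappa-1}E(xx',xB+x'A),
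\]
where $(x,x')$ runs over the classes in $\Z^2/\Z(A,B)$ with $xB>x'A$. For $M=\sm A\beta0B$ with $\beta$ modulo $B$, put
\[
S_M^+(\tau)=B^{-\kappa}\sum_{(x,x')}\sum_{d\ge1}d^{\kappa-1}E(xx',xB+x'A)\,\e\bigl(d(x\tau-x'M\tau)\bigr).
\]
The sum over $\beta$ detects the condition that the index of $G$ be congruent to $x'd$ modulo $B$. So the preceding expression is the coefficient of $q^m$ in
\begin{equation}\label{gen}
2t^{k+j-1}\sum_MB^{-j-2}G(M\tau)S_M^+(\tau).
\end{equation}
If $M$ is divisible by $3$, shifting $(x,x')$ by $(A/3,B/3)$ preserves $D$ and the exponential, and adds $2t/3$ to $r$. Then $S_M^+=0$ by Lemma~\ref{eis}(2).

\emph{Step 3: modularity.} Give $\mathrm M_2(\Z)$ the quadratic form $-\det$. For any primitive $M$ of determinant $t$, the lattice $M^\perp$ has signature $(2,1)$ and dual $\mathrm M_2(\Z)/\Z M$. A matrix $X$ gives a dual vector of norm $D/4t$, where $l=\det X$ and $r=\tr(X\,\mathrm{adj}\,M)$. Its class in the discriminant group is $r\bmod2t$.

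We may therefore apply Borcherds' additive lift \cite[Theorem~14.3]{Bo} to $(E_r)$. The lift is a holomorphic function, homogeneous of degree $-\kappa$, on the cone over the period domain. For a primitive isotropic lattice vector $z_0$ and a point $W$ with $(W,z_0)=1$, its value is a constant plus
\[
\sum_X\sum_{d\ge1}d^{\kappa-1}E(l,r)\,\e(d(X,W)).
\]
Here $X$ runs over the dual vectors orthogonal to $z_0$, modulo $\Z z_0$, with $\mathrm{Im}(X,W)>0$. We do not need the value of the constant.

Let $S_M(\tau)$ be the value of the lift at $M\sm\tau{-\tau^2}1{-\tau}$. The isometries $X\mapsto\gamma'X\gamma$ give $S_{\gamma'M\gamma}=S_M|_{2\kappa}\gamma$ for $\gamma,\gamma'\in\Gamma$. For upper triangular $M$, take $z_0=\sm0100$ and $X=\diag(x,x')$. This gives $S_M=\mathrm{const}+S_M^+$. So $S_{\diag(t,1)}$ is a modular form of weight $2\kappa$ on $\Gamma_0(t)$. By Lemma~\ref{eis}(4), it equals $E(0,1)G_\chi$, where $G_\chi$ is the Eisenstein series
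\[
G_\chi=\sum_{d,d'\ge1}\chi(d)\bar\chi(d')d'^{\,2\kappa-1}q^{dd'}.
\]
The coefficient of $q^m$ in each $G(M\tau)$ is $\approx0$. So we may replace $S_M^+$ by $S_M$ in \eqref{gen}. This gives
\begin{equation}\label{trace}
\bar\lambda(\cE_m)\approx2t^{k+j-1}E(0,1)\,a(m;\Phi),\qquad\Phi=\sum_{\gamma\in\Gamma_0(t)\backslash\Gamma}\bigl(G(t\tau)G_\chi(\tau)\bigr)\big|_w\gamma .
\end{equation}

\emph{Step 4: the $\theta$-component.} Let $m$ run over products of distinct primes $\ell\equiv1\bmod t$. By Lemma~\ref{Em}(1), the left side of \eqref{trace} is
\[
\sum_{\theta'}\bar\lambda(\cE_1^{\theta'})\prod_{\ell\mid m}\bigl(\theta'(T(\ell))-\ell^{k-2}-\ell^{k+j-1}\bigr),
\]
where $\theta'$ runs over the characters of Proposition~\ref{coh}. Decompose $\Phi$ into eigenforms. Then \eqref{trace} is a linear relation between finitely many multiplicative functions, including $\sigma_{j+1}(m)$. The function $a(m;f)$ arises from $\theta$ on the left and from $f$ on the right. Each of the other functions differs from it at infinitely many of our primes. For the inner characters, this follows from the Ramanujan bound. For the rest it follows from Chebotarev's theorem, since the $p$-adic Galois representations involved are unramified at $3$, while $\Q(\e(1/t))$ is totally ramified there. Linear independence of multiplicative functions gives
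\[
\bar\lambda(\cE_1^\theta)\sim(\Phi,f)/(f,f).
\]

By Lemma~\ref{dir}, $G_\chi$ is a unit times $\sum_{(Nc,d)=1}\chi(cd)(Nc\tau+d)^{-2\kappa}$. Up to a unit, this is the sum over $x\in(\Z/N)^\times$ of $\chi(x)$ times the Eisenstein series of $\Gamma_0(t)$ at the cusp $x/N$. That cusp has width one, and the expansion of $G(t\tau)$ there is $N^{-j-2}G(\tau+x^{-1}/N)$. Unfolding, with Hecke summation and analytic continuation, gives
\begin{align*}
(\Phi,f)&\sim\frac{\Gamma(w-1)}{\pi^{w-1}}\sum_{m\ge1}\frac{\chi(m)\sigma_{j+1}(m)a(m;f)}{m^s}\Big|_{s=w-1}\\
&=\frac{\Gamma(w-1)}{\pi^{w-1}}\cdot\frac{L(w-1,f\otimes\chi)L(2\kappa,f\otimes\chi)}{L(2\kappa,\chi^2)}.
\end{align*}
Since $\pi^{-2\kappa}\Gamma(2\kappa)L(2\kappa,\chi^2)$ is a unit, the proposition follows.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

Let $t_1\in\cR$ annihilate $\mathcal S_{k,j}$. We show that $\ord\theta(t_1)\ge m_\fp$.

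Take $P$ as in Lemma~\ref{P} and $t_0$ as in Lemma~\ref{sep}. The principal part $P|t_0t_1$ is integral by Lemma~\ref{int}. It lies in $\sP'$, because its terms have $a,b\ge1$. So $\bar\lambda(P|t_0t_1)$ is integral, by Proposition~\ref{lam}(1).

By Proposition~\ref{coh} and Lemma~\ref{P}, the operator $t_0t_1$ kills every component of the class of $P$ except $P^\theta$. The $\theta$-eigenspace is a line, and $\partial(\cE_1)\ne0$. Hence $P^\theta=\bigl(\partial(P)/\partial(\cE_1)\bigr)\cE_1^\theta$. The integers $w-1$ and $2\kappa$ have opposite parity. So Lemma~\ref{Em}(3) and Proposition~\ref{value} give
\begin{multline*}
\bar\lambda(P|t_0t_1)\sim\frac{\theta(t_1)\,\xi}{\zeta(-1-j)\,L^{\alg}(k+j,f)}\\
\times\frac{\eta\,\Omega^+\Omega^-}{(f,f)}\cdot\frac{\partial(P)}{\Omega^{(-1)^k}}\cdot L^{\alg}(w-1,f\otimes\chi)\cdot L^{\alg}(2\kappa,f\otimes\chi).
\end{multline*}
Each of the four factors on the second line has $\ord\le0$, by Lemma~\ref{eta}, Lemma~\ref{P} and Proposition~\ref{nv}. So the fraction on the first line is integral. This says that $\ord\theta(t_1)\ge m_\fp$.

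Thus $\theta\bmod\fp^{m_\fp}$ factors through $\T$, which is the first assertion. The algebra $\T$ is finite, torsion-free and reduced. Its local factor at the kernel of $\T\to\F$ is non-zero, and it therefore supports an eigenform $F$. This form satisfies \eqref{harder}. If $F$ is the only such form, the local factor is $\cO$, and the congruence holds modulo $\fp^{m_\fp}$. \qed

\section{Numerical examples}\label{s:ex}

The search in \cite[\S6]{KT} left five triples $(k,j,p)$ undecided:
\[
(6,20,593),\quad(7,20,37),\quad(4,30,71),\quad(13,12,71),\quad(9,16,67).
\]
The obstacles were an irregular prime, a possibly reducible or a dihedral residual representation, and a congruence between elliptic forms. Theorem~\ref{main}(A) allows all of these.

The following examples show the limits of the theorem. The ratios of critical values are Manin's \cite{Ma}. The vanishing of the spaces $\mathcal S_{k,j}$ follows from the dimension formulas in \cite{Pe,Tb}.

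\begin{ex}[The periods at an Eisenstein prime]\label{ex691}
Let $f=\Delta$, $(k,j)=(5,4)$ and $p=691$. Then $\mathcal S_{5,4}=0$ and $\Lambda(9,f)/\Lambda(11,f)=691/1620$. If the periods are chosen to make all modular symbols integral, then $691$ divides the algebraic part of $L(9,f)$, and the conjecture fails. With our periods this algebraic part is a unit, and $691$ appears in the denominator of $L^{\alg}(11,f)$.
\end{ex}

\begin{ex}[Non-ordinary small primes]
Let $w=16$, $(k,j)=(4,10)$ and $p=13$. This prime is not ordinary for $f$. We have $\Lambda(14,f)/\Lambda(12,f)=936/245$. The representation $\overline\rho_f$ is irreducible, so all modular symbols are integral. Hence $13\mid L^{\alg}(14,f)$. But $\mathcal S_{4,10}=0$, so the conjecture fails at $p=w-3$.

Here $p-1=j+2$, so this example does not test the corrected exponent $m_\fp$. For that, take $w=18$, $(k,j)=(6,8)$ and $p=11$, or $w=18$, $(k,j)=(7,6)$ and $p=13$; only in the second case is $p-1\nmid j+2$. In that case $\overline\rho_f$ is irreducible, $f$ is not ordinary, and $\Lambda(11,f)/\Lambda(13,f)=13/55$. So $m_\fp\ge1$, whereas $\mathcal S_{7,6}=0$. Thus ordinarity cannot be omitted from (B).
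\end{ex}

\begin{ex}[The denominator of $\zeta(-1-j)$]
Let $p=w-1$. Every primitive form of weight $p+1$ is ordinary, and $p\nmid\zeta(1-w)$, so (B) holds. For $k\ge4$ the correction term vanishes. Hence, for $k\ge4$, Harder's congruence holds for all $p\ge w-1$.

For $k=3$ the correction is needed. Take $p=37$, so that $(k,j)=(3,34)$. The module $\Sym^{36}(\F^2)$ is the space of functions of sum zero on $\mathbb P^1(\F_{37})$. By Shapiro's lemma, modular symbols of weight $38$ modulo $37$ are modular symbols of weight two for $\Gamma_0(37)$. Under this identification, $\{0,\infty\}(1)$ corresponds to $-\{0,\infty\}$. Let $f$ and $\fp$ correspond to the elliptic curve of conductor $37$ and rank one. Its $L$-function vanishes at $1$, so $\fp$ divides $L^{\alg}(1,f)\sim L^{\alg}(37,f)$. But $\mathcal S_{3,34}=0$. This agrees with Theorem~\ref{main}, since $37$ divides the denominator of $\zeta(-35)$.
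\end{ex}

\end{document}
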